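# Junctions of 3D crystals with Coulomb interactions: derivation of the band diagram from the reduced Hartree–Fock model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Diodes, heterojunctions and metal contacts at equilibrium are described by band diagrams: the bands of each material are shifted by a macroscopic potential, which solves a nonlinear Poisson equation with interface conditions. In this article we derive this description from the reduced Hartree–Fock model with Coulomb interactions at zero temperature. We first show that a lattice-matched planar junction of two arbitrary 3D crystals has a self-consistent potential, unique up to a constant, and a well-defined band offset. We next consider the ground state of a finite neutral body of size $L$, made of polyhedral pieces of metals and insulators and containing $O(L)$ dopant atoms. We prove that its rescaled Coulomb potential converges, as $L\to\infty$, to the solution of an obstacle problem. The obstacles are the band edges, the coefficients are the dielectric matrices, and the source is the charge of the dopants at the local Fermi level. No smallness, stability or common-gap assumption is made.

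## 1. Introduction

### 1.1. Physical background and mathematical models

The theory of semiconductor devices rests on a few rules. A macroscopic potential bends the bands of each material. It solves Poisson's equation with the dielectric constant of the material and the charge of the ionized dopants, and free carriers appear where a band edge reaches the Fermi level [18]. At an interface the potential jumps by an amount fixed by the atomic structure of the interface [2], and interface states may pin the Fermi level [3]. The mathematical literature on devices starts from these rules. For instance, free boundary problems for depletion regions are obtained in [4] as singular limits of a classical Poisson–Boltzmann model.

The reduced Hartree–Fock (rHF) model [21] is a natural quantum model from which to derive the rules, since it is convex and distinguishes metals from insulators. Perfect crystals were treated in [9] and local defects of insulators in [6]. The result closest to ours is due to Cancès and Lewin [7]. They obtained the linear equation $-\operatorname{div}(\varepsilon\nabla W)=4\pi\nu$ for a fixed charge spread over a length $L\to\infty$ in an infinite insulator. The potential is then of order $1/L$, so the bands do not bend. Perturbative results at positive temperature are given in [10, 15].

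Less is known about junctions. Cao [8] constructed the junction of two quasi 1D systems whose Fermi levels lie in a common gap, with p–n junctions as one motivation. A slab removed from the homogeneous electron gas is studied in [5]. To our knowledge, there is no derivation of band offsets, Schottky barriers, work functions or depletion layers from the rHF model.

In this article we derive all of them from the ground state of a finite system. The band bending is of order one, and the mean-field Hamiltonian need not have a gap at the Fermi level. The ground state is therefore not a perturbation of any known state.

### 1.2. Summary of main results

Section 2 introduces the building blocks. Theorem 2.4 attaches to each crystal $\alpha$ an interval $J_\alpha$ of admissible potential shifts. It is a point for a metal and has the length of the gap for an insulator. The theorem also constructs the planar junction $\Gamma$ of two crystals, with its own interval $J_\Gamma$ and its potential jump $a_\Gamma^+-a_\Gamma^-$. We then define the dielectric matrix $\varepsilon$ and the grand potential $\mathcal G_p$ of a dopant of type $p$.

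Section 3 contains the main result, Theorem 3.3. For a finite device of size $L$, the mean-field potential measured from the Fermi level behaves like $V_\alpha(x)+\phi(x/L)$ in the material $\alpha$. Here $V_\alpha$ is periodic, and $\phi$ is a local minimizer of

$$\int\Big(\frac1{8\pi}\,\varepsilon\nabla\phi\cdot\nabla\phi-\sum_pN_p\,\mathcal G_p(\phi)\Big),$$

where the $N_p$ are the doping profiles. The constraints are that $\phi\in J_\alpha$ in the material $\alpha$, and that the two traces on a face $\Gamma$ satisfy $\phi^--a_\Gamma^-=\phi^+-a_\Gamma^+\in J_\Gamma$. As one consequence, the Fermi level of a large metallic polyhedron converges to minus a weighted average of the work functions of its faces (Corollary 3.4).

The key step is a local monotonicity inequality between two arbitrary self-consistent states (Lemma 4.1). Its boundary term is a flux which obeys Gauss's law for the free charge. It lets us compare the ground state with different explicit states in different regions.

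Several ideas are borrowed. The block-diagonal cut-offs come from [12]. The limit is identified by Minty's method [16] with the oscillating test functions of Murat and Tartar [17]. The scaling of the dopants is that of Cioranescu and Murat [11]. The a priori bound uses the Hoffmann-Ostenhof differential inequality [14] and maximum principles in the spirit of Thomas–Fermi–von Weizsäcker theory [20].

As in [6, 8], the nuclei are smeared and clamped, and spin is omitted. Two crystals in contact must share a lattice in the plane of contact; their periods in the normal direction are arbitrary. We do not obtain a rate of convergence.

## 2. A reduced Hartree–Fock description of crystals and planar junctions

### 2.1. Mathematical preliminaries

**Self-consistent states.** For a real $V\in L^\infty(\mathbb R^3)$ let $H_V=-\frac12\Delta+V$. We absorb the Fermi level into $V$. A *Fermi state* of $V$ is a self-adjoint operator $\gamma$ such that

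$$\mathbf 1_{(-\infty,0)}(H_V)\le\gamma\le\mathbf 1_{(-\infty,0]}(H_V).$$

It has a continuous kernel, and its density is $\rho_\gamma(x)=\gamma(x,x)$.

**Definition 2.1.** Let $\mu\in L^\infty(\mathbb R^3)$ be real. A *solution for $\mu$* is a pair $(V,\gamma)$, where $V\in L^\infty$, $\gamma$ is a Fermi state of $V$, and

$$-\Delta V=4\pi(\rho_\gamma-\mu).$$

Its *size* is $\|V\|_\infty+\|\mu\|_\infty$.

**Finite systems.** Let $\mu\ge0$ be bounded and compactly supported, with $\int\mu\in\mathbb N^*$. Let $D(f,g)=\iint f(x)g(y)|x-y|^{-1}dx\,dy$. A *ground state* is a minimizer of

$$\operatorname{Tr}\big(-\tfrac12\Delta\gamma\big)+\tfrac12D(\rho_\gamma-\mu,\rho_\gamma-\mu)\quad\text{on}\quad\Big\{0\le\gamma\le1,\ \operatorname{Tr}\gamma=\int\mu\Big\}.$$

Ground states exist and share the same density; see [21] and [6, Section 1]. The Euler–Lagrange equation says that, for some Fermi level $\epsilon_{\rm F}\le0$, the pair $(V,\gamma)$ is a solution for $\mu$, where

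$$V=(\rho_\gamma-\mu)\star|\cdot|^{-1}-\epsilon_{\rm F}.\tag{2.1}$$

We need two a priori estimates.

**Lemma 2.2 (Uniform bound).** *The potential (2.1) is bounded by a constant depending only on $\|\mu\|_\infty$.*

If $P$ is a Fermi state which is a projector, we write $P^\perp=1-P$, and for another Fermi state $\gamma$,

$$Q=\gamma-P,\quad Q^{++}=P^\perp QP^\perp\ge0,\quad Q^{--}=PQP\le0,\quad n=\rho_{Q^{++}}-\rho_{Q^{--}}.$$

Thus $n$ is the density of excited electrons plus the density of holes.

**Lemma 2.3 (Comparison).** *Let $(V_i,\gamma_i)$ be solutions for $\mu_i$, $i=1,2$, of size at most $M$. For concentric balls $B_R\subset B_{2R}$ with $R\geq 1$,*

$$\int_{B_R}|\nabla(V_1-V_2)|^2\le C_M\Big(R+\int_{B_{2R}}|\mu_1-\mu_2|\Big).$$

*If $0\notin\sigma(H_{V_2})$, the same bound holds for $\int_{B_R}n$, computed with $\gamma=\gamma_1$ and $P=\gamma_2$. The constant then also depends on $\operatorname{dist}(0,\sigma(H_{V_2}))$.*

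These lemmas are proved in Sections 4.1 and 4.2.

### 2.2. Crystals and planar junctions

A *crystal* is a bounded density $\mu_\alpha\ge0$, periodic with respect to a lattice $\mathcal R_\alpha$ of rank three. The vacuum $\mu_0=0$ counts as a crystal, with any lattice.

A *planar junction* of two crystals $\alpha$ and $\beta$ is a bounded density $\mu_\Gamma\ge0$ with the following two properties, in suitable orthonormal coordinates.

- For some $d\geq 0$, it equals a translate of $\mu_\alpha$ on $\{x_1<-d\}$ and a translate of $\mu_\beta$ on $\{x_1>d\}$.
- It is invariant under a rank-two lattice $\Lambda\subset\mathcal R_\alpha\cap\mathcal R_\beta\cap\{x_1=0\}$.

The nuclei in the layer $|x_1|\le d$ are otherwise arbitrary. We omit translations from the notation when they are clear.

**Theorem 2.4 (Ground state of a planar junction).**

1. **(Existence and uniqueness.)** *Every crystal has a solution with periodic potential, and every planar junction has a solution with $\Lambda$-periodic potential $V_\Gamma$. These potentials are unique up to additive constants.*

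2. **(Gap or pinning.)** *Let $V_\alpha$ be the potential of the crystal, shifted to have mean zero. Let $J_\alpha$ (resp. $J_\Gamma$) be the set of $c\in\mathbb R$ such that $V_\alpha+c$ (resp. $V_\Gamma+c$) is the potential of a solution. This set is a non-empty closed interval. For $c$ in its interior, $0$ is not in the spectrum of the Hamiltonian, and the Fermi state does not depend on $c$.*

3. **(Band offset.)** *There are constants $a_\Gamma^\pm$ such that, uniformly in $(x_2,x_3)$,*
$$\lim_{x_1\to-\infty}(V_\Gamma-V_\alpha)=a_\Gamma^-,\qquad\lim_{x_1\to+\infty}(V_\Gamma-V_\beta)=a_\Gamma^+.$$
*Moreover $J_\Gamma+a_\Gamma^-\subset J_\alpha$ and $J_\Gamma+a_\Gamma^+\subset J_\beta$.*

The proof is given in Section 4.3. For perfect crystals these facts are known [6, 9].

We call a crystal or a junction *pinned* if its interval is a point, and *gapped* otherwise. Pinned crystals are the metals and semimetals. An insulator with band edges $E_v<E_c$ has $J_\alpha=[-E_c,-E_v]$, and the vacuum has $J_0=[0,\infty)$.

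We always have $0\in J_\Gamma$. For a gapped junction we choose $V_\Gamma$ so that $0$ is interior to $J_\Gamma$. The jump $a_\Gamma^+-a_\Gamma^-$ and the intervals $J_\Gamma+a_\Gamma^\pm$ do not depend on this choice.

### 2.3. Dielectric matrix and dopants

**Dielectric matrix.** Suppose that $0\notin\sigma(H_V)$. Let $R_z=(z-H_V)^{-1}$, and let $\mathfrak C$ be a contour enclosing exactly the negative spectrum. The independent-particle response kernel is

$$\chi_V(x,y)=\frac1{2\pi\mathrm i}\oint_{\mathfrak C}R_z(x,y)R_z(y,x)\,dz.$$

For a gapped crystal, $\chi_\alpha:=\chi_{V_\alpha+c}$ is independent of $c\in\operatorname{int}J_\alpha$. Denoting by $\langle\cdot\rangle$ the average of a periodic function, we set for $\xi\in\mathbb R^3$

$$\xi\cdot\varepsilon_\alpha\xi=\min_h\Big\langle|\nabla h|^2+2\pi\int\chi_\alpha(\cdot,y)\,\big(h(\cdot)-h(y)\big)^2dy\Big\rangle.\tag{2.2}$$

The minimum runs over all $h\in H^1_{\rm loc}$ such that $h(x)-\xi\cdot x$ is periodic with mean zero. This is a real-space form of the Adler–Wiser formula [1, 7]. For the vacuum, $\varepsilon_0=1$.

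**Lemma 2.5.** *Formula (2.2) defines a symmetric matrix $\varepsilon_\alpha\ge1$. The minimizer $h_\xi$ is unique and linear in $\xi$. The functions $h_\xi-\xi\cdot x$, $\nabla h_\xi$ and $\Delta h_\xi$ are bounded.*

The proof is given in Section 4.4.

**A single dopant.** Let $\alpha$ be a gapped crystal other than the vacuum, with Fermi state $P$. A dopant is a bounded, compactly supported change $\nu$ of the nuclear density, of any size and sign. For $c\in\operatorname{int}J_\alpha$, define

$$\mathcal G(c)=\min_Q\Big\{\operatorname{Tr}_P\big((H_{V_\alpha}+c)Q\big)+\tfrac12D(\rho_Q-\nu,\rho_Q-\nu)\Big\}-c\int\nu.\tag{2.3}$$

Here $\operatorname{Tr}_PA=\operatorname{Tr}(PAP)+\operatorname{Tr}(P^\perp AP^\perp)$, understood in the form sense. The minimum runs over self-adjoint $Q$ with $-P\le Q\le P^\perp$ and $\operatorname{Tr}\big((1-\Delta)(Q^{++}-Q^{--})\big)<\infty$.

We use the following result of Cancès, Deleurence and Lewin ([6, Theorem 2]; see [7, Theorem 1] for general crystals). A minimizer $Q_c$ exists. The potential $w_c=(\rho_{Q_c}-\nu)\star|\cdot|^{-1}$ satisfies $w_c\in L^6$ and $\nabla w_c,\Delta w_c\in L^2$, and $P+Q_c$ is a Fermi state of $V_\alpha+c+w_c$.

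In particular $w_c$ is bounded, and $(V_\alpha+c+w_c,P+Q_c)$ is a solution for $\mu_\alpha+\nu$. The minimum in (2.3) lies between $0$ and $\frac12D(\nu,\nu)$. Hence $\mathcal G$ is concave and bounded, and it extends continuously to $J_\alpha$. The excess number of electrons belongs to its superdifferential:

$$q(c):=\operatorname{Tr}_PQ_c-\int\nu\ \in\ \partial\mathcal G(c).$$

## 3. Macroscopic limit for a doped device

### 3.1. Mathematical description of the device

Let $\Omega_1,\dots,\Omega_I$ be disjoint bounded open polyhedra, and let $\Omega_0$ be the complement of their closures. Their boundaries consist of a finite union $\Sigma$ of segments, the *edges*, and finitely many relatively open planar *faces* $\Gamma$, each separating two regions.

We fix a crystal $\mu_\alpha$ for each $\Omega_\alpha$, with the vacuum in $\Omega_0$. For each face we fix a planar junction $\mu_\Gamma$, parallel to it, of the two adjacent crystals. Along a sequence $L\to\infty$ we consider nuclear densities

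$$\mu_L=\mu_L^0+\sum_j\nu_{p_j}(\cdot-y_j).$$

**Assumption 1 (Materials).** The densities $\mu_L$ are non-negative, uniformly bounded, supported in balls $B(0,CL)$, and have positive integer total charge. Moreover:

- There are vectors $k_{\alpha,L}$ such that $\mu_L^0=\mu_\alpha(\cdot-k_{\alpha,L})$ on $LK$, for every compact $K\subset\Omega_\alpha$ and all large $L$.
- For each $x_0\in\Gamma$ there are a ball $B$ centered at $x_0$ and vectors $k_L$ with $k_L/L\to x_0$, such that $\mu_L^0=\mu_\Gamma(\cdot-k_L)$ on $LB$ for all large $L$.

Nothing more is required near the edges. A simple example is $\mu_L^0=\sum_\alpha\mathbf 1_{L\Omega_\alpha}\mu_\alpha$, where all lattices are $\mathbb Z^3$, the regions are unions of lattice cubes, and $L\in\mathbb N$.

**Assumption 2 (Dopants).** There are finitely many types $\nu_p$. Each has a gapped host $\alpha=\alpha(p)$ other than the vacuum, and a grand potential $\mathcal G_p$ given by (2.3). The sites $y_j$ of type $p$, which depend on $L$, lie in $L\Omega_\alpha\cap(k_{\alpha,L}+\mathcal R_\alpha)$. They satisfy

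$$\frac1L\sum_{p_j=p}\delta_{y_j/L}\rightharpoonup N_p(x)\,dx\quad\text{with }N_p\in L^\infty,\qquad\min_{i\ne j}|y_i-y_j|\to\infty,$$

$$\lim_{\delta\to0}\ \limsup_{L\to\infty}\ \frac1L\sum_{0<|y_i-y_j|\le\delta L}\frac1{|y_i-y_j|}=0.\tag{3.1}$$

Condition (3.1) holds, for example, if the mutual distances are at least a constant times $L^{2/3}$. The concentration of dopants is of order $L^{-2}$. This is the regime in which depletion layers are as wide as the device.

### 3.2. Definition of the macroscopic problem

Near a face $\Gamma$, let $a_\Gamma$ be the step function equal to $a_\Gamma^\pm$ on its two sides. Let $\mathcal A$ be the convex set of $\phi\in L^\infty(\mathbb R^3)$ such that:

- $\phi\in H^1_{\rm loc}(\Omega_\alpha)$ and $\phi\in J_\alpha$ a.e. in $\Omega_\alpha$, for $\alpha=0,\dots,I$;
- near each point of a face $\Gamma$, the function $\phi-a_\Gamma$ is in $H^1$, and its trace on $\Gamma$ lies in $J_\Gamma$.

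We write $\nabla\phi$ for the piecewise gradient. We set $\varepsilon=\varepsilon_\alpha$ in gapped regions, and $\varepsilon=1$ in pinned regions, where $\phi$ is constant.

**Definition 3.1.** A function $\phi\in\mathcal A$ *solves the macroscopic problem* if the following two conditions hold. First,

$$\frac1{4\pi}\int\varepsilon\nabla\phi\cdot\nabla(v-\phi)\ \ge\ \sum_p\int N_p\,\big(\mathcal G_p(v)-\mathcal G_p(\phi)\big)\tag{3.2}$$

for all $v\in\mathcal A$ such that $v-\phi$ has compact support in $\mathbb R^3\setminus\Sigma$. Second, $\phi$ is harmonic outside some ball, and $\phi=\phi_\infty+O(|x|^{-2})$ for a constant $\phi_\infty$.

The second condition expresses neutrality. The first contains the rules recalled in the introduction.

- In an insulator, the band edges measured from the Fermi level are $E_v+\phi\le0$ and $E_c+\phi\ge0$. In an open set where they stay away from zero,
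$$-\operatorname{div}(\varepsilon_\alpha\nabla\phi)\in4\pi\sum_pN_p\,\partial\mathcal G_p(\phi).$$
For fully ionized dopants, $\operatorname{Tr}_PQ_c=0$, and this is the equation of a depletion layer.
- Free carriers are the Lagrange multipliers of the constraint $\phi\in J_\alpha$.
- A pinned face imposes a Dirichlet condition. Every contact with a metal is pinned, by Theorem 2.4. Its Schottky barrier, the trace of $E_c+\phi$, is thus independent of the doping and of the shape of the device.
- Across a gapped face, the normal component of $\varepsilon\nabla\phi$ is continuous as long as the trace of $\phi-a_\Gamma$ stays away from $\partial J_\Gamma$.

### 3.3. Properties of the device

**Proposition 3.2 (Uniqueness).** *Two solutions of the macroscopic problem differ by a constant. They coincide if at least one crystal or one face is pinned.*

The proof is given in Section 4.5. In particular, $\phi-\phi_\infty$ is always uniquely determined.

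**Theorem 3.3 (Derivation of the band diagram).** *Suppose that Assumptions 1 and 2 hold. Let $\gamma_L$ be a ground state for $\mu_L$, with Fermi level $\epsilon_L$. Then the macroscopic problem has a solution $\phi$, and for every $\alpha=0,\dots,I$,*

$$\big((\rho_{\gamma_L}-\mu_L)\star|\cdot|^{-1}\big)(Lx)-V_\alpha(Lx-k_{\alpha,L})\ \xrightarrow[L\to\infty]{}\ \phi(x)-\phi_\infty,$$

*strongly in $L^2_{\rm loc}(\Omega_\alpha)$ and weakly in $H^1_{\rm loc}(\Omega_\alpha)$. If at least one crystal or one face is pinned, then also $\epsilon_L\to-\phi_\infty$.*

The proof occupies Sections 4.6 to 4.8. Already for a single metal, the theorem gives a rigorous form of the patch effect [13].

**Corollary 3.4 (Work function).** *Let the device be one undoped convex polyhedron $\Omega_1$ filled with a metal. Define the work function $W_\Gamma\ge0$ of a face as the limit of $V_\Gamma$ on the vacuum side. Let $\mathfrak m$ be the equilibrium probability measure of $\overline{\Omega_1}$ for the kernel $|x-y|^{-1}$. Then*

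$$\lim_{L\to\infty}\epsilon_L=-\sum_\Gamma\mathfrak m(\Gamma)\,W_\Gamma.$$

This is proved in Section 4.9.

## 4. Proofs of the results

We fix $\theta\in C_c^\infty(B(0,2))$ such that $0\le\theta\le1$, $\theta=1$ on $B(0,1)$, and $\sqrt{1-\theta^2}$ is smooth. Constants may depend on the sizes of the solutions involved. We begin with three standard facts.

**Kernels.** By elliptic regularity, every $f$ in the range of $\mathbf 1_{(-\infty,0]}(H_V)$ satisfies $\|f\|_{W^{1,\infty}}\le C\|f\|_2$. Hence $\gamma$ and $H_V\gamma$ have bounded Lipschitz kernels, for any Fermi state $\gamma$. For $g\in C_c^\infty$, the operator $g\mathbf 1_{(-\infty,0]}(H_V)$ is trace class [19, Section B.9]. Commuting $\Delta$ with $g$ shows that $(1-\Delta)g\gamma$ is trace class too.

**Compactness.** Consider solutions $(V_k,\gamma_k)$ for $\mu_k$, of bounded size, with $\mu_k\to\mu$ in $L^1_{\rm loc}$. Along a subsequence, $V_k$ converges in $C^1_{\rm loc}$ and the kernels of $\gamma_k$ converge locally uniformly. The limit is a solution for $\mu$. Indeed, $H_{V_k}$ converges in the strong resolvent sense. The inequalities $f_1(H_{V_k})\le\gamma_k\le f_2(H_{V_k})$ therefore pass to the limit, for bounded continuous $f_1\le\mathbf 1_{(-\infty,0)}$ and $f_2\ge\mathbf 1_{(-\infty,0]}$.

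**Gapped potentials.** Suppose that $\operatorname{dist}(0,\sigma(H_V))\ge\delta>0$, and let $P$ be the Fermi state. The Combes–Thomas estimate [19, Section B.7] gives constants $C,\kappa>0$, depending only on $\delta$ and $\|V\|_\infty$, such that for $z\in\mathfrak C$

$$|R_z(x,y)|\le C\frac{\mathrm e^{-10\kappa|x-y|}}{|x-y|},\qquad\big(|P|+|\nabla_xP|+|\Delta_xP|\big)(x,y)\le C\mathrm e^{-10\kappa|x-y|}.\tag{4.1}$$

The second bound follows from Cauchy's formula for the bounded kernels $P$ and $H_VP$, and from interior elliptic estimates. For two such potentials $V$ and $V'$, the resolvent identity gives

$$|R_z-R_z'|(x,y)\le C\int\frac{\mathrm e^{-10\kappa(|x-x'|+|x'-y|)}}{|x-x'|\,|x'-y|}\,|V-V'|(x')\,dx'.\tag{4.2}$$

### 4.1. Proof of Lemma 2.2

Write $\rho=\rho_\gamma$, $H=H_V$ and $M=\|\mu\|_\infty$. The function $V$ is continuous and tends to $-\epsilon_{\rm F}\ge0$ at infinity.

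**Lower bound.** Since $\gamma\ne0$, we have $m:=-\inf V>0$. The infimum is attained, say at the origin. For $s>0$, the mean of $V+m\ge0$ over the sphere $\partial B_s$ equals

$$\int_{B_s}(\mu-\rho)(y)\big(|y|^{-1}-s^{-1}\big)\,dy.$$

Taking $s\le1$ gives $\int_{B_1}(V+m)\le C_0M$, and taking $s=2$ gives $\int_{B_1}\rho\le C_0M$, for a universal constant $C_0$.

Choose orthonormal functions $f_1,\dots,f_K\in C_c^\infty(B_1)$ with $K=\lceil C_0M\rceil+1$. By the spectral theorem, $H+m\ge m(1-\gamma)$. Therefore

$$m\le m\Big(K-\int_{B_1}\rho\Big)\le\sum_i\langle f_i,(H+m)f_i\rangle\le C_M.$$

As $\gamma\le\mathrm e^{-H}$, the Feynman–Kac formula then gives $\rho\le\mathrm e^m$.

**Upper bound.** The trace-class operator $\gamma$ is a sum of eigenprojectors of $H$, with non-negative weights and non-positive eigenvalues. Hence, in the sense of distributions,

$$\tfrac14\Delta\rho\ge V\rho.\tag{4.3}$$

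It follows that $\Delta(V+\rho)\ge4(V-\pi)\rho$. With $b=\pi+\mathrm e^m$, the function $h=\max(V+\rho,b)$ is thus subharmonic on $\mathbb R^3$. Note also that $\rho\to0$ at infinity, since it is Lipschitz and integrable.

If $-\epsilon_{\rm F}\le b$, the maximum principle gives $V\le b$, as required. Otherwise $h=V+\rho$ outside a ball. For large $R$, neutrality then gives

$$\int h\,\Delta\big[\theta(\cdot/R)\big]=4\pi\int(\mu-\rho)\,\theta(\cdot/R)+O(R^{-2})\longrightarrow0.$$

The non-negative measure $\Delta h$ therefore vanishes, and $h\equiv-\epsilon_{\rm F}>b$. Then $V>\pi$ everywhere and $\gamma=0$, a contradiction. ∎

### 4.2. Proof of Lemma 2.3 and a flux inequality

**A trace identity.** Write $H_i=H_{V_i}=H_i^+-H_i^-$, where $H_i^-=-H_i\gamma_i$ is the negative part, and let $U=V_1-V_2$. Let $X$ be self-adjoint and bounded on both $L^2$ and $H^2$. Assume that $(1-\Delta)X\gamma$ is trace class for every Fermi state $\gamma$. Then

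$$0\le S_{12}:=\operatorname{Tr}(H_1^+X\gamma_2X)+\operatorname{Tr}\big(H_1^-X(1-\gamma_2)X\big)=\operatorname{Tr}(XH_1X\gamma_2)-\operatorname{Tr}(X^2H_1\gamma_1).$$

Since $\gamma_1$ commutes with $H_1$, we may replace $X^2H_1$ by

$$\tfrac12(X^2H_1+H_1X^2)=XH_1X+\tfrac12[X,[X,H_1]].$$

Exchanging the indices and adding, we obtain

$$\operatorname{Tr}\big(XUX(\gamma_1-\gamma_2)\big)+S_{12}+S_{21}=-\frac12\sum_{i=1,2}\operatorname{Tr}\big([X,[X,H_i]]\,\gamma_i\big).\tag{4.4}$$

We will combine this with Poisson's equation, which gives for real $g\in C_c^\infty$

$$\int g^2U(\rho_{\gamma_1}-\rho_{\gamma_2})=\frac1{4\pi}\int\nabla(g^2U)\cdot\nabla U+\int g^2U(\mu_1-\mu_2).\tag{4.5}$$

**Proof of Lemma 2.3.** Take $X=g=\theta(\cdot/R)$, centered on the balls. Then $[g,[g,H_i]]=-|\nabla g|^2$. Moreover, $\nabla(g^2U)\cdot\nabla U=|\nabla(gU)|^2-U^2|\nabla g|^2$. As $U$ and the densities are bounded, (4.4) and (4.5) give

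$$\frac1{4\pi}\int|\nabla(gU)|^2+S_{21}\le CR+C\int_{B_{2R}}|\mu_1-\mu_2|.$$

This proves the first claim. Now let $\gamma_2=P$ and $|H_2|\ge\delta$. Using $Q^{++}-Q^{--}=\gamma_1+P-\gamma_1P-P\gamma_1$, we get

$$\begin{aligned}\delta^{-1}S_{21}&\ge\operatorname{Tr}(P^\perp g\gamma_1g)+\operatorname{Tr}\big(Pg(1-\gamma_1)g\big)\\&=\int g^2n+\operatorname{Re}\iint\big(g(x)-g(y)\big)^2P(x,y)\gamma_1(y,x)\,dx\,dy.\end{aligned}$$

By (4.1), the last term is $O(\int|\nabla g|^2)=O(R)$. ∎

**The flux inequality.** The error $O(R)$ above has the same order as the macroscopic energy, so it must be improved. Fix a reference solution $(V_*,P)$ for $\mu_*$, with $0\notin\sigma(H_{V_*})$. For a solution $(V,\gamma)$ for $\mu$ and a real $G\in C_c^\infty$, define

$$e=|\nabla(V-V_*)|^2+n,\qquad G_{\rm o}=PGP^\perp+P^\perp GP=[P,G](1-2P),$$

$$\Phi[G](x)=\frac1{4\pi}\nabla G\cdot\nabla(V-V_*)(x)-\operatorname{Re}\int G_{\rm o}(x,y)\,Q(y,x)\,dy,$$

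$$\omega_G(x)=\sup_y\ \mathrm e^{-\kappa|x-y|}\big(|\nabla G|+|\nabla^2G|\big)(y).$$

The flux $\Phi[G]$ is linear in $G$. Its second term accounts for the polarization of the Fermi sea.

**Lemma 4.1.** *With a constant depending only on $V_*$, we have*

$$|\Phi[G]|\le C\omega_G\sqrt e,\qquad\int\Phi[G]=\int G\,\big(\rho_{Q^{++}}+\rho_{Q^{--}}-\mu+\mu_*\big).\tag{4.6}$$

*For any two solutions, with $U=V_1-V_2$, and any real $g\in C_c^\infty$,*

$$\frac1{4\pi}\int g^2|\nabla U|^2+\int U\,(\Phi_1-\Phi_2)[g^2]+\int g^2U(\mu_1-\mu_2)\le C\int\omega_g^2\,\big(\sqrt{e_1}+\sqrt{e_2}\big).\tag{4.7}$$

*Proof.* We have $Q^{++}-Q^{--}=Q^2+\gamma-\gamma^2\ge Q^2$ and $Q=Q^{++}-Q^{--}+PQ+QP$. Since $n$ is bounded, it follows that

$$\int|Q(x,y)|^2dy\le n(x),\qquad|\rho_Q|\le C\sqrt n.\tag{4.8}$$

Say that an operator is *of order $f$* if its kernel is bounded by $Cf(x)\mathrm e^{-\kappa|x-y|}$. The weight satisfies

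$$\omega_g(y)\le\mathrm e^{\kappa|x-y|}\omega_g(x),\qquad|g(x)-g(y)|\le|x-y|\,\mathrm e^{\kappa|x-y|}\omega_g(x).$$

The rate $10\kappa$ in (4.1) absorbs these exponential factors in all the products below.

The kernel of $[P,g]$ is $P(x,y)(g(y)-g(x))$. Hence, with $T=g_{\rm o}$, the operators $T$, $\nabla T$, $\Delta T$ and their adjoints are of order $\omega_g$. Applied to $G$, this proves the first part of (4.6), by (4.8). The second part follows from Poisson's equation and the identity $\operatorname{Tr}((G-G_{\rm o})Q)=\operatorname{Tr}(G(Q^{++}+Q^{--}))$.

We now apply (4.4) with $X=g-T=PgP+P^\perp gP^\perp$. This is allowed because $(1-\Delta)T$ is trace class. Since $X$ commutes with $P$, we have $\operatorname{Tr}([X,[X,H_i]]P)=0$. We may therefore replace $\gamma_i$ by $Q_i$ in the right-hand side of (4.4). Next,

$$[X,[X,H_i]]=-|\nabla g|^2+K_i,\qquad K_i=-[g,[T,H_i]]-[T,[g,H_i]]+[T,[T,H_i]].$$

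As $[g,H_i]=\nabla g\cdot\nabla+\frac12\Delta g$, the operator $K_i$ is of order $\omega_g^2$. By (4.8), the right-hand side of (4.4) is bounded by that of (4.7).

Finally, $X^2=g^2-(g^2)_{\rm o}-T^2$ and $[X,[X,U]]=K_1-K_2$. Hence $XUX$ is the self-adjoint part of $U\big(g^2-(g^2)_{\rm o}\big)$, up to an operator of order $\omega_g^2$. We insert this in (4.4), drop $S_{12}+S_{21}\ge0$, and use (4.5). This gives (4.7). ∎

### 4.3. Proof of Theorem 2.4

**Existence and uniqueness.** Let $\mu\ge0$ be bounded and invariant under a lattice $\Lambda$ of rank two or three. If $\mu=0$, then $(0,0)$ is a solution. Otherwise, take ground states for $\mu\mathbf 1_{B_R}$, along radii $R\to\infty$ for which the charge is an integer. Lemma 2.2 and compactness give a solution $(V,\gamma)$ for $\mu$.

For each generator $\tau$ of $\Lambda$, Lemma 2.3 gives

$$\int_{B_R}|\nabla(V(\cdot+\tau)-V)|^2\le CR.$$

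The ball $B_R$ contains at least $cR^{3/2}$ disjoint balls of radius $R^{1/4}$ centered on $\Lambda$. On one of them, these integrals are all $O(R^{-1/2})$. We translate its center to the origin and let $R\to\infty$. This yields a solution for which each $V(\cdot+\tau)-V$ is constant. Since $V$ is bounded, these constants vanish.

If $V_1$ and $V_2$ are two $\Lambda$-periodic potentials of solutions, then $\int_{B_R}|\nabla(V_1-V_2)|^2$ either vanishes or grows at least like $R^2$. Lemma 2.3 excludes the second case.

**Gap or pinning.** The sets $J_\alpha$ and $J_\Gamma$ are closed, by compactness. Let $c<c'$ belong to one of them, with Fermi states $\gamma$ and $\gamma'$, and let $H$ be the unshifted Hamiltonian. Then

$$\gamma'\le\mathbf 1_{(-\infty,-c']}(H)\le\mathbf 1_{(-\infty,-c)}(H)\le\gamma.$$

By Poisson's equation, $\gamma$ and $\gamma'$ have the same density, so these four operators coincide. Thus $H$ has no spectrum in $(-c',-c)$, and item 2 follows.

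**Band offset.** We treat the limit $x_1\to+\infty$. Replacing the Fermi state of the junction by a limit of averages of its translates, we may assume that it is $\Lambda$-periodic. Let $W=V_\Gamma-V_\beta$. A bar denotes the average in $(x_2,x_3)$, and $w=\overline W$.

If $\beta$ is gapped, we take as reference $V_*=V_\beta+c_*$ with $c_*\in\operatorname{int}J_\beta$. If it is pinned, we simply put $e=|\nabla W|^2$. Lemma 2.3 and periodicity give $\int_R^{2R}\overline e\le C/R$ for large $R$. Hence

$$\int_R^\infty\overline e\le C/R.\tag{4.9}$$

Since $\nabla W$ is uniformly Hölder continuous, $\nabla W$ and $W-w$ tend to zero uniformly as $x_1\to\infty$. Translating by vectors of $\mathcal R_\beta$ and using compactness, we see that each limit point $a$ of $w$ satisfies $J_\Gamma+a\subset J_\beta$. In particular $a\in J_\beta$. It remains to show that $w$ converges, which is now clear if $\beta$ is pinned.

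Let $\beta$ be gapped and fix $s\in(0,1)$. We claim that, for large $R$,

$$w\big([R,(1+s)R]\big)\subset J_\beta\quad\Longrightarrow\quad\int_{(1+s)R}^\infty|w'|^2\le C_sR^{-3/2}.\tag{4.10}$$

Put $\ell=\sqrt R$. By (4.9), there is an interval $\mathcal I=[t-\ell,t+2\ell]\subset[R,(1+s)R]$ with $\int_{\mathcal I}\overline e\le C_sR^{-3/2}$. Since $w(t)\in J_\beta$, the pair $(V_\beta+w(t),P)$ is a solution, and its $e$ and $\Phi$ vanish.

We apply (4.7) to the junction and to this solution, with $g=h(x_1)\theta(x/T)$. Here $h$ rises from $0$ to $1$ on $[t,t+\ell]$, with $|h'|+|h''|\le C/\ell$. By (4.6), (4.9) and the Cauchy–Schwarz inequality, the terms coming from derivatives of $\theta(\cdot/T)$ are $O(T^{3/2})$. Dividing by $T^2$ and letting $T\to\infty$ gives

$$\int_{t+\ell}^\infty|w'|^2\le\frac C\ell\int_{\mathcal I}\overline{|W-w(t)|\sqrt e}+\frac C{\ell^2}\int_{\mathcal I}\overline{\sqrt e}+C\mathrm e^{-\kappa\ell}.$$

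By Poincaré's inequality, the first term is at most $C\int_{\mathcal I}\overline e$. The second is at most $C\ell^{-3/2}(\int_{\mathcal I}\overline e)^{1/2}$. This proves (4.10).

Suppose that $w$ does not converge. Its limit points then form a non-trivial interval in $J_\beta$. There are thus $c$ and $\delta>0$ with $[c-2\delta,c+2\delta]\subset J_\beta$, such that $w(R_0)=c$ for arbitrarily large $R_0$. By (4.9), we can fix $s$, independently of $R_0$, so that $|w-c|\le\delta$ on $[R_0,(1+s)R_0]$.

Let $R_k=(1+s)^kR_0$. If $w([R_k,R_{k+1}])\subset J_\beta$, then (4.10) bounds the oscillation of $w$ on $[R_{k+1},R_{k+2}]$ by $C_s'R_k^{-1/4}$. For $R_0$ large, the sum of these bounds is less than $\delta$. By induction, $w$ stays in $J_\beta$ and the bounds hold for all $k$. Hence $w$ converges, a contradiction. ∎

### 4.4. Proof of Lemma 2.5

Suppose that $0\notin\sigma(H_V)$. The derivative of the Fermi projector in the direction $h$ is

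$$\mathcal L_V[h]=\frac1{2\pi\mathrm i}\oint_{\mathfrak C}R_z\,h\,R_z\,dz,\qquad\rho_{\mathcal L_V[h]}=\int\chi_V(\cdot,y)h(y)\,dy.$$

It vanishes when $h$ is constant. We may therefore subtract $h(x)$ from $h$ when computing the kernel at $(x,y)$. By (4.1), for any Lipschitz $h$,

$$|\mathcal L_V[h](x,y)|\le C\mathrm e^{-\kappa|x-y|}\,\sup_{x'}\mathrm e^{-\kappa|x-x'|}|\nabla h(x')|.\tag{4.11}$$

The kernel $\chi_V$ is real and symmetric, is bounded by $C|x-y|^{-2}\mathrm e^{-\kappa|x-y|}$, and satisfies $\int\chi_V(x,y)\,dy=0$. For real $f\in C_c^\infty$, the residue theorem gives

$$\iint\chi_V(x,y)|f(x)-f(y)|^2=-2\operatorname{Tr}(f\mathcal L_V[f])=4\int_0^\infty\big\|\mathrm e^{-tH_V/2}P^\perp fP\mathrm e^{tH_V/2}\big\|_{\rm HS}^2\,dt\ge0.$$

The left-hand side is then non-negative for complex $f$ too. For a smooth competitor $h$ in (2.2), take $f=\theta(\cdot/T)\mathrm e^{\mathrm ith}$. Divide by $T^3t^2$, let $T\to\infty$, and then let $t\to0$. This shows that the second term of (2.2) is non-negative.

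That term is also at most $C\langle|\nabla h|^2\rangle$. The Lax–Milgram theorem now gives the minimizer, its linearity in $\xi$, and $\varepsilon_\alpha\ge1$. The Euler–Lagrange equation is

$$-\Delta h_\xi=4\pi\int\chi_\alpha(\cdot,y)h_\xi(y)\,dy.$$

Its right-hand side is periodic and locally in $L^6$. Hence $h_\xi$ is Lipschitz, and $\Delta h_\xi$ is bounded by (4.11). ∎

For later use, define the displacement field

$$\mathbf D_V[h](x)=\nabla h(x)+2\pi\int_0^1\!\!\int\chi_V(x^+,x^-)\big(h(x^+)-h(x^-)\big)\,y\,dy\,dt,$$

where $x^+=x+(1-t)y$ and $x^-=x-ty$. Writing the increments of a test function as integrals of its gradient, we find

$$\operatorname{div}\mathbf D_V[h]=\Delta h+4\pi\rho_{\mathcal L_V[h]}.\tag{4.12}$$

For a gapped crystal we write $\mathcal L_\alpha$ and $\mathbf D_\alpha$. The field $\mathbf D_\alpha[h_\xi]$ is bounded, periodic and divergence-free. By (2.2) and the Euler–Lagrange equation, its average is $\varepsilon_\alpha\xi$.

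### 4.5. Proof of Proposition 3.2

The difference $u=\phi_1-\phi_2$ is bounded and lies in $H^1_{\rm loc}(\mathbb R^3\setminus\Sigma)$. Let $g\in C_c^\infty(\mathbb R^3\setminus\Sigma)$ with $0\le g\le1$. We test the inequality for $\phi_1$ with $\phi_1-g^2u$, and the inequality for $\phi_2$ with $\phi_2+g^2u$. By concavity, the sum of the right-hand sides is non-negative. Hence

$$\int g^2|\nabla u|^2\le C\int g\,|\nabla g|\,|\nabla u|.$$

Segments have zero capacity. There are thus cut-offs $g_k$, vanishing near $\Sigma$ and equal to $1$ outside a fixed ball, with $g_k\to1$ a.e. and $\|\nabla g_k\|_2\to0$. Take $g=g_k\theta(\cdot/R)$. Since $\nabla u=O(|x|^{-3})$ at infinity, we get

$$\int g^2|\nabla u|^2\le C\|\nabla g_k\|_2^2+C/R.$$

Therefore $u$ is constant. If a crystal or a face is pinned, the constraints force this constant to vanish. ∎

### 4.6. Proof of Theorem 3.3

Let $V_L$ be the potential (2.1). By Lemma 2.2, the solutions $(V_L,\gamma_L)$ have bounded size. Pass to any subsequence along which $V_L(L\cdot)\rightharpoonup\phi$ weakly-$*$ in $L^\infty$ and $-\epsilon_L\to\phi_\infty$. We show that $\phi$ solves the macroscopic problem, with this value at infinity.

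**Local coordinates.** Fix $x_0\notin\Sigma$. If $x_0\in\Omega_\alpha$, we regard it as lying on a fictitious face, with $\mu_\Gamma=\mu_\alpha$. We translate the macroscopic variable by $x_0$ and the microscopic variable by $Lx_0+o(L)$. Then $\mu_L^0=\mu_\Gamma$ on $4LB$, for a small ball $B$ centered at the origin.

Put $\mu_*=\mu_\Gamma$ and $V_*=V_\Gamma$. There are $O(L)$ dopants, so Lemma 2.3 gives

$$\int_{2LB}|\nabla(V_L-V_*)|^2\le CL,\qquad\text{and}\qquad\int_{2LB}e\le CL\ \text{ if $\Gamma$ is gapped}.\tag{4.13}$$

By Theorem 2.4, $V_*(L\cdot)\rightharpoonup a_\Gamma$. Therefore

$$u_L:=(V_L-V_*)(L\cdot)\longrightarrow u:=\phi-a_\Gamma\tag{4.14}$$

weakly in $H^1(2B)$ and strongly in $L^2(2B)$. The traces on $\{x_1=0\}$ also converge in $L^2$.

**The limit belongs to $\mathcal A$.** By compactness and the definition of $J_\Gamma$, for each $\eta>0$ there are $R,\delta>0$ with the following property. Consider a solution, within our bound on the size, whose nuclear density equals $\mu_\Gamma$ on $B(0,R)$ and which satisfies $\int_{B(0,R)}|\nabla(V-V_\Gamma)|^2\le\delta$. Then $\operatorname{dist}(V-V_\Gamma,J_\Gamma)\le\eta$ on the unit cell of $\Lambda$.

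We apply this around each point of $\Lambda\cap LB$. The number of these points is of order $L^2$. By (4.13) and the bound on the number of dopants, the hypotheses fail at only $O(L)$ of them. Hence the trace of $u$ lies in $J_\Gamma$.

For $x_0\in\Omega_\alpha$, the same argument with $\mathcal R_\alpha$ in place of $\Lambda$ gives $\phi\in J_\alpha$ a.e. near $x_0$. Thus $\phi\in\mathcal A$.

**The variational inequality near a gapped face.** Suppose that $\Gamma$, real or fictitious, is gapped, and let $P$ be the Fermi state of $V_*$. Let $J(x)$ be $J_\alpha-a_\Gamma^-$, $J_\Gamma$ or $J_\beta-a_\Gamma^+$, according as $x_1<0$, $x_1=0$ or $x_1>0$. These intervals contain $J_\Gamma$, so $0$ is interior to each of them. We shift the argument of $\mathcal G_p$ by the value of $a_\Gamma$ in its host, so that it becomes a function of $u$.

Call $\psi\in C_c^\infty(\mathbb R^3)$ *strictly admissible* if $\psi(x)\in\operatorname{int}J(x)$ for all $x$. The next lemma realizes such a function by an exact solution.

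**Lemma 4.2 (Test states).** *Let $\psi$ be strictly admissible. For large $L$ there is a solution $(\widetilde V,\widetilde\gamma)$ for a density $\widetilde\mu$, with the following properties.*

1. *$|\widetilde V-V_*-\psi(\cdot/L)|+|\widetilde\mu-\mu_*|+\sqrt{\widetilde e}\le C_\psi/L$.*
2. *$\limsup_LL^{-1}\int\widetilde e\le C\|\nabla\psi\|_2^2$, where $C$ does not depend on $\psi$.*
3. *If $f_L\rightharpoonup f$ in $H_0^1(B)$, then*
$$\frac1L\int f_L(\cdot/L)\,(\mu_*-\widetilde\mu)\longrightarrow\frac1{4\pi}\int\varepsilon\nabla\psi\cdot\nabla f.$$

Comparing the ground state with these states, and with the ground states of single dopants, gives the following inequality.

**Lemma 4.3 (Minty inequality).** *Let $\psi$ be strictly admissible, and let $\zeta\in C_c^\infty(B)$ with $0\le\zeta\le1$. Put $m_p(u,\psi)=\max\{q\,(u-\psi):q\in\partial\mathcal G_p(\psi)\}$. Then*

$$\begin{aligned}\frac1{4\pi}\int\varepsilon\nabla\psi\cdot\nabla\big(\zeta^2(u-\psi)\big)\le{}&\sum_p\int\zeta^2N_p\,m_p(u,\psi)\\&+C_\zeta\big(1+\|\nabla\psi\|_2\big)\|u-\psi\|_{L^2(\operatorname{supp}\nabla\zeta)},\end{aligned}\tag{4.15}$$

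*where $C_\zeta$ does not depend on $\psi$.*

We prove these lemmas in Sections 4.7 and 4.8.

Let $v+a_\Gamma$ be a competitor in (3.2), with $v-u$ compactly supported in $B$. Choose $\zeta=1$ near that support. For $t,\lambda\in(0,1)$, put

$$\psi=(1-t)u+t\lambda v\quad\text{on }2B.$$

This bounded function and its trace take values in $\lambda'J(x)$, where $\lambda'=1-t+t\lambda<1$.

We first check that (4.15) applies to $\psi$. Let $\Pi$ be the projection of $\mathbb R$ onto $\lambda'J_\Gamma$. The function $\psi-\Pi(\psi)$ has zero trace. By Hardy's inequality, it can be cut off near the plane at an arbitrarily small cost in $H^1_{\rm loc}(2B)$. The resulting convex combination of $\psi$ and $\Pi(\psi)$ lies in $\lambda'J_\Gamma$ near the plane, and in $\lambda'J(x)$ elsewhere. We mollify it, and multiply by a fixed cut-off equal to $1$ on $B$ and supported in $2B$.

This gives strictly admissible functions which converge to $\psi$ in $H^1(B)$, with gradients bounded in $L^2$ uniformly in $t$ and $\lambda$. Their values stay in compact subsets of the open intervals, on which $m_p$ is bounded and upper semicontinuous. By Fatou's lemma, (4.15) passes to the limit.

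Since $u-\psi=-\frac t{1-t}(\lambda v-\psi)$, concavity gives

$$m_p(u,\psi)\le-\frac t{1-t}\big(\mathcal G_p(\lambda v)-\mathcal G_p(\psi)\big).$$

Now let $\lambda\to1$. The last term of (4.15) disappears, because $v=u$ on $\operatorname{supp}\nabla\zeta$. After division by $t$, we obtain for $\psi=(1-t)u+tv$

$$\frac1{4\pi}\int\varepsilon\nabla\psi\cdot\nabla(v-u)\ge\frac1{1-t}\sum_p\int N_p\big(\mathcal G_p(v)-\mathcal G_p(\psi)\big).$$

Letting $t\to0$ gives (3.2) for this competitor.

**General competitors.** Let $(g_i)$ be a finite smooth partition of unity on the support of $v-\phi$. Suppose that (3.2) holds for each $\phi+g_i(v-\phi)$. Then it holds for $v$, by summation and the concavity inequality

$$\mathcal G_p\big(\phi+g_i(v-\phi)\big)-\mathcal G_p(\phi)\ge g_i\big(\mathcal G_p(v)-\mathcal G_p(\phi)\big).$$

In a pinned crystal, $v=\phi$. We have therefore proved (3.2) whenever $v-\phi$ vanishes near the pinned faces. On a pinned face, $v-\phi$ has zero trace. Cutting it off near that face, again by Hardy's inequality, gives the general case.

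**Behavior at infinity.** We return to the original coordinates. Choose $R_0$ so that $B(0,R_0)$ contains the polyhedra and $L^{-1}\operatorname{supp}\mu_L$. Let $\mathcal N_L(s)=\int_{|x|>s}\rho_{\gamma_L}$. By neutrality, the mean of $V_L$ over the sphere of radius $t\ge R_0L$ is

$$-\epsilon_L-\int_t^\infty\mathcal N_L(s)\,s^{-2}\,ds.\tag{4.16}$$

Since $V_L$ is uniformly bounded, this gives $\mathcal N_L(2R_0L)\le CL$.

If $\phi_\infty=0$, the spherical means of $\phi$ outside $B(0,R_0)$ are non-positive. Since $\phi\in J_0=[0,\infty)$ there, $\phi$ vanishes outside this ball.

If $\phi_\infty>0$, we use that $V_L$ is superharmonic outside $B(0,R_0L)$. The maximum principle gives $V_L\ge-\epsilon_L-CL/|x|$ there. Hence, for some $R_1\ge2R_0$ and large $L$, we have $V_L\ge\phi_\infty/2$ outside $B(0,R_1L)$. Testing (4.3) with $1-\theta(\cdot/(R_1L))$ gives

$$\mathcal N_L(2R_1L)\le CL^{-2}\mathcal N_L(R_1L)\le C/L.$$

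Thus $\phi$ is harmonic outside $B(0,2R_1)$, and by (4.16) its spherical means there equal $\phi_\infty$. As $\phi$ is bounded, $\phi=\phi_\infty+O(|x|^{-2})$.

**Conclusion.** The function $\phi$ solves the macroscopic problem. By (2.1) and (4.14), the convergence stated in the theorem holds along our subsequence. By Proposition 3.2, the limit $\phi-\phi_\infty$ does not depend on the subsequence. If a crystal or a face is pinned, neither does $\phi_\infty$. Hence the whole sequence converges. ∎

### 4.7. Proof of Lemma 4.2

Let $v_i$ be the periodic part of the minimizer in (2.2) for the $i$-th basis vector. We use the crystal $\alpha$ for $x_1<-1$ and the crystal $\beta$ for $x_1>1$, and glue the two functions with a smooth cut-off. Define

$$\widetilde W(x)=\psi(x/L)+\frac1L\sum_{i=1}^3v_i(x)\,(\partial_i\psi)(x/L),\qquad V_s=V_*+s\widetilde W,\quad0\le s\le1.$$

By Lemma 2.5, $|\nabla\widetilde W|+|\Delta\widetilde W|\le C_\psi/L$.

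**The gap stays open.** There is a macroscopic layer $|x_1|\le\delta'$ in which $s\psi$ stays in a compact subset of $\operatorname{int}J_\Gamma$. Fix $R$ and let $L\to\infty$. On each ball of radius $R$, the potential $V_s$ is then uniformly close to one of $V_\Gamma+c$, $V_\alpha+c$ or $V_\beta+c$. We use the first when the center of the ball satisfies $|x_1|\le\delta'L$, and Theorem 2.4 otherwise. In each case $c$ lies in a fixed compact subset of the interior of the corresponding interval.

There is thus $\delta>0$, independent of $R$ and $s$, such that $\|H_{V_s}f\|_2\ge\delta\|f\|_2$ for large $L$ and all $f\in H^2$ supported in such a ball. A quadratic partition of unity at scale $R$ then gives, for all $f\in H^2$,

$$\delta\|f\|_2\le\|H_{V_s}f\|_2+\frac CR\|f\|_{H^1}\le\|H_{V_s}f\|_2+\frac{C'}R\big(\|H_{V_s}f\|_2+\|f\|_2\big).$$

Choosing $R$ large, we find that $\operatorname{dist}(0,\sigma(H_{V_s}))\ge\delta/4$ for all $s$ and large $L$.

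**Definition of the state.** Let $\widetilde V=V_*+\widetilde W$, let $\widetilde\gamma$ be its Fermi projector, and let $\widetilde\mu=\rho_{\widetilde\gamma}+\Delta\widetilde V/4\pi$. Differentiating in $s$ and using (4.12), we get

$$\widetilde Q=\int_0^1\mathcal L_{V_s}[\widetilde W]\,ds,\qquad\widetilde\mu-\mu_*=\frac1{4\pi}\operatorname{div}\widetilde{\mathbf D},\qquad\widetilde{\mathbf D}:=\int_0^1\mathbf D_{V_s}[\widetilde W]\,ds.$$

Since $\widetilde\gamma$ is a projector, $\widetilde n(x)=\int|\widetilde Q(x,y)|^2dy$. Item 1 now follows from (4.11).

**Passage to the limit.** Fix $x$ with $x_1<0$, and put $\xi=\nabla\psi(x)$. The case $x_1>0$ is identical. At bounded distance from $Lx$, we have uniformly

$$V_s-V_\alpha\to a_\Gamma^-+s\psi(x)\in\operatorname{int}J_\alpha,\qquad L\nabla\widetilde W-\nabla h_\xi\to0.$$

By (4.1), (4.2) and dominated convergence,

$$\big\|L\widetilde Q(Lx,\cdot)-\mathcal L_\alpha[h_\xi](Lx,\cdot)\big\|_2\to0,\qquad L\widetilde{\mathbf D}(Lx)-\mathbf D_\alpha[h_\xi](Lx)\to0.$$

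These quantities are uniformly bounded. They also decay exponentially with the distance from $x$ to $\operatorname{supp}\psi$, uniformly in $L$. Hence both limits hold in $L^2(dx)$.

The operator $\mathcal L_\alpha$ does not depend on the constant added to $V_\alpha$. Thus $\|\mathcal L_\alpha[h_\xi](Lx,\cdot)\|_2+|\nabla h_\xi|\le C|\xi|$, with $C$ independent of $\psi$. This proves item 2.

The left-hand side of item 3 equals

$$\frac1{4\pi}\int\nabla f_L(x)\cdot L\widetilde{\mathbf D}(Lx)\,dx.$$

For fixed $\xi$, the field $\mathbf D_\alpha[h_\xi](L\cdot)$ is bounded and divergence-free, and converges weakly-$*$ to $\varepsilon_\alpha\xi$. Since $f_L\to f$ strongly in $L^2$,

$$\nabla f_L\cdot\mathbf D_\alpha[h_\xi](L\cdot)=\operatorname{div}\big(f_L\,\mathbf D_\alpha[h_\xi](L\cdot)\big)\longrightarrow\nabla f\cdot\varepsilon_\alpha\xi$$

in distributions, and hence weakly in $L^2$. We take for $\xi$ the $i$-th basis vector, test against $\mathbf 1_{\{x_1<0\}}\partial_i\psi$, and sum over $i$. Together with the other half-space, this proves item 3. ∎

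### 4.8. Proof of Lemma 4.3

We use a large radius $r$ and a small parameter $\eta$. In this proof, $o(1)$ denotes a quantity which tends to zero, uniformly in $j$, when first $L\to\infty$ and then $r\to\infty$. Sums run over the dopants with $y_j\in LB$. The symbols $e$ and $\Phi$ refer to $(V_L,\gamma_L)$, and the reference is always $(V_*,P)$. Put

$$U=V_L-\widetilde V,\qquad\zeta_L=\zeta(\cdot/L),\qquad\theta_j=\theta\big((\cdot-y_j)/r\big),$$

$$B_j=B(y_j,3r),\qquad A_j=B_j\setminus B(y_j,r/2),\qquad E_j=\int_{B_j}e.$$

For large $L$ the balls $B_j$ are disjoint. By (4.13), $\sum_j(1+E_j)\le CL$.

Let $\omega_j(x)=r^{-1}\mathrm e^{-\kappa d_j(x)}$, where $d_j$ is the distance to the annulus $\{r\le|\cdot-y_j|\le2r\}$. Up to a constant, this weight dominates $\omega_{\theta_j}$ and $\omega_{\theta_j^2}$. Its integral outside $A_j$ is $o(1)$. For uniformly bounded functions $f$ and $f'$, we thus have

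$$\begin{aligned}\int\omega_j|ff'|&\le r^{-1}\|f\|_{L^2(A_j)}\|f'\|_{L^2(A_j)}+o(1),\\\int\omega_j^2|f|&\le Cr^{-1/2}\|f\|_{L^2(A_j)}+o(1).\end{aligned}\tag{4.17}$$

**Away from the dopants.** We apply (4.7) to the ground state and the test state, with

$$g=\zeta_L\prod_j(1-\theta_j^2)^{1/2},\qquad g^2=\zeta_L^2-\sum_j\zeta_L^2\theta_j^2.$$

On the support of $g$ we have $\mu_L=\mu_*$. Moreover,

$$\omega_g^2\le CL^{-2}\mathrm e^{-2\kappa\operatorname{dist}(\cdot,LB)}+C\sum_j\omega_j^2.$$

By (4.13), (4.17) and item 1 of Lemma 4.2, the right-hand side of (4.7) is $o(1)L$.

For fixed $r$, each of the functions

$$\widetilde\Phi[\zeta_L^2\theta_j^2],\qquad\zeta_L^2\theta_j^2(\mu_*-\widetilde\mu),\qquad\Phi\big[(\zeta_L^2-\zeta_L(y_j)^2)\theta_j^2\big]$$

has $L^1$ norm $O(1/L)$. Dropping the first term of (4.7), we therefore obtain

$$\int\zeta_L^2U(\mu_*-\widetilde\mu)\le-\int U\,(\Phi-\widetilde\Phi)[\zeta_L^2]+\sum_j\zeta_L(y_j)^2\int U\,\Phi[\theta_j^2]+o(1)L.\tag{4.18}$$

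Divide this inequality by $L$. By (4.14), $U(L\cdot)$ tends to $u-\psi$, weakly in $H^1(2B)$ and strongly in $L^2(2B)$. By item 3 of Lemma 4.2, the left-hand side tends to that of (4.15).

For the first term on the right we use (4.6), together with the bound

$$\omega_{\zeta_L^2}\le C_\zeta L^{-1}\mathrm e^{-\kappa\operatorname{dist}(\cdot,\,L\operatorname{supp}\nabla\zeta)}.$$

By the Cauchy–Schwarz inequality, (4.13) and item 2 of Lemma 4.2, its limit superior is at most the last term of (4.15). It remains to estimate the sum in (4.18).

**Near a dopant.** For each type $p$, choose a function $c_p$ which is constant on the cubes of a fine grid and satisfies $|c_p-\psi|\le\eta$ in the part of $B$ occupied by the host. We take its values in a compact subset, independent of $\eta$, of the interior of the domain of $\mathcal G_p$.

Let $c_j=c_{p_j}(y_j/L)$. Let $(V_j,\gamma_j)$ be the solution of Section 2.3 for a single dopant at $y_j$, at the level $c_j$. If the host lies on the left, for example, then

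$$V_j=V_\alpha+a_\Gamma^-+c_j+w_j.$$

Let $q_j=q_{p_j}(c_j)$ be its excess number of electrons. Up to translations, only finitely many of these solutions occur. The numbers $q_j$ are bounded independently of $\eta$.

Since the $N_p$ are functions, all but $o(L)$ dopants lie on their host's side of the plane, at distance at least $\sqrt L$ from it. Each remaining dopant contributes $O(1)$ to (4.18) for fixed $r$, so these can be ignored.

Around any other dopant, $\mu_L$ agrees on $B_j$ with the nuclear density of $(V_j,\gamma_j)$. By Theorem 2.4 and (4.2), the reference potential, its gradient and the kernel of $P$ approach those of the perfect host there, as $L\to\infty$. Relative to the perfect host, $|\nabla w_j|^2+n_j$ is integrable, and $w_j\in L^6$. Using (4.6) and Hölder's inequality, we get

$$\int_{A_j}e_j=o(1),\qquad r^{-1}\|w_j\|_{L^2(A_j)}=o(1),\qquad\int\Phi_j[\theta_j^2]=q_j+o(1).\tag{4.19}$$

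Put $Y_j=V_j-\widetilde V$ and $\eta_j=c_j-\psi(y_j/L)$. The function $Y_j$ is uniformly bounded, and $Y_j=\eta_j+w_j+o(1)$ on $B_j$, with an error that vanishes as $L\to\infty$ for fixed $r$. Let $U_j$ be the mean of $U$ on $B_j$.

We apply (4.7) to $(V_L,\gamma_L)$ and $(V_j,\gamma_j)$, with $g=\theta_j$. Here $V_L-V_j=U-Y_j$. With all fluxes evaluated at $\theta_j^2$, we obtain

$$\begin{aligned}\int U\Phi\le{}&U_j\int\Phi_j+\int(U-U_j)\Phi_j+\eta_j\int(\Phi-\Phi_j)\\&+\int(Y_j-\eta_j)(\Phi-\Phi_j)+C\int\omega_j^2\big(\sqrt e+\sqrt{e_j}\big).\end{aligned}$$

We estimate the five terms on the right.

- The first equals $q_jU_j+o(1)$, by (4.19).
- For the second, Poincaré's inequality gives $r^{-1}\|U-U_j\|_{L^2(B_j)}\le C\sqrt{E_j}+o(1)$. By (4.6), (4.17) and (4.19), this term is $o(1)(1+E_j)$.
- For the third, the identity in (4.6) gives $|\int\Phi|\le E_j+C$. This term is thus at most $(C\eta+o(1))(1+E_j)$, with $C$ independent of $\eta$.
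- The last two are $o(1)(1+E_j)$, again by (4.6), (4.17) and (4.19).

Summing over $j$, we find

$$\frac1L\sum_j\zeta_L(y_j)^2\int U\,\Phi[\theta_j^2]\le\frac1L\sum_j\zeta_L(y_j)^2q_jU_j+C\eta+o(1).\tag{4.20}$$

**Averaging over the dopants.** Let $\widehat U_L$ be $U(L\cdot)$ multiplied by a fixed cut-off, equal to $1$ near $\overline B$ and supported in $2B$. It is bounded in $H^1(\mathbb R^3)$. Let $\upsilon_{j,t}$ be the uniform probability measure on $B(y_j/L,t)$, and put

$$\sigma_t=\frac1L\sum_j\zeta_L(y_j)^2q_j\,\upsilon_{j,t}.$$

The sum on the right of (4.20) is $\int\widehat U_L\,d\sigma_{3r/L}$.

Fix a small $\delta>0$. By Newton's theorem, the neutral measures $\upsilon_{j,3r/L}-\upsilon_{j,\delta}$ do not interact when their centers are more than $2\delta$ apart. Two distinct ones always have mutual energy at most $2L/|y_i-y_j|$ in absolute value. Each has self-energy $O(L/r)$. Hence

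$$\Big|\int\widehat U_L\,d(\sigma_{3r/L}-\sigma_\delta)\Big|^2\le C\,D(\sigma_{3r/L}-\sigma_\delta,\sigma_{3r/L}-\sigma_\delta)\le\frac Cr+\frac CL\sum_{0<|y_i-y_j|\le2\delta L}\frac1{|y_i-y_j|}.$$

For fixed $\delta$, the means of $\widehat U_L$ over balls of radius $\delta$ centered in $B$ converge uniformly to those of $u-\psi$. The step functions $q_p(c_p)$ are continuous almost everywhere. Assumption 2 therefore gives the limit of $\int\widehat U_L\,d\sigma_\delta$ as $L\to\infty$. Letting $\delta\to0$ and using (3.1), we conclude that

$$\frac1L\sum_j\zeta_L(y_j)^2q_jU_j=\sum_p\int\zeta^2N_p\,q_p(c_p)\,(u-\psi)+o(1).$$

Finally, let $\eta\to0$. The graph of $\partial\mathcal G_p$ is closed, so $\limsup q_p(c_p)(u-\psi)\le m_p(u,\psi)$ pointwise. By Fatou's lemma, (4.18) and (4.20) give (4.15). ∎

### 4.9. Proof of Corollary 3.4

By item 3 of Theorem 2.4, every face is pinned and $W_\Gamma\in J_0=[0,\infty)$. Put $\phi_\infty=\sum_\Gamma\mathfrak m(\Gamma)W_\Gamma$. Inside $\Omega_1$, let $\phi$ be the single element of $J_1$. Outside, let $\phi$ be the bounded harmonic function with boundary values $W_\Gamma$ and limit $\phi_\infty$ at infinity.

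This harmonic function is non-negative and smooth up to the open faces. Hence $\phi\in\mathcal A$. For every competitor $v$, the difference $v-\phi$ has zero trace, so (3.2) holds with equality.

The equilibrium measure is the normalized harmonic measure seen from infinity. The coefficient of $|x|^{-1}$ in the expansion of $\phi$ is therefore proportional to $\sum_\Gamma\mathfrak m(\Gamma)(W_\Gamma-\phi_\infty)=0$. Thus $\phi$ solves the macroscopic problem, and Proposition 3.2 and Theorem 3.3 give the result. ∎
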